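\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\zp}{\mathbb{Z}_{p}}
\newcommand{\fp}{\mathbb{F}_{p}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Divided powers and the failure of Hodge degeneration over $\Z$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$ we construct a smooth projective scheme over $\Z$
whose reduction modulo $p$ has a non-degenerate Hodge to de Rham
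spectral sequence. The examples are compactifications $X_n$ of the
moduli space of $n$-pointed curves of genus one, and degeneration
fails as soon as $n\geq 2p+11$. For large $n$ the crystalline
cohomology of $X_n$ has $p$-torsion, and $X_n$ carries an indivisible
global form whose de Rham class is divisible by any prescribed integer.
\end{abstract}

\section{Introduction.}

Let $X$ be a smooth projective scheme over $\Z$. For each prime $p$ its
de Rham cohomology with coefficients in $\zp$ carries a Hodge
filtration and a Frobenius map. Schwarz and Shapiro \cite{ss} gave a
construction of the latter based on the fact that Grassmann rings have
divided powers. The relation between the two structures is well
understood for $p>\dim X$. In that range the Hodge to de Rham spectral
sequence of $X\otimes\fp$ degenerates, by Deligne and Illusie
\cite{di}. For smaller $p$ the divisibility estimates of
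\cite{mazur,ss} become weaker, and Mazur's theorem that Frobenius
determines the Hodge numbers needs the absence of torsion in Hodge
cohomology as a hypothesis.

Deligne and Illusie asked whether a lifting suffices for degeneration
in every dimension. The question stayed open until Petrov
\cite{petrov} found counterexamples of dimension $p+1$ over the Witt
vectors. He starts from an abelian scheme with an action of a finite
group and approximates the quotient stack by a complete intersection.
Neither step is available over $\Z$, where there are no nonzero abelian
schemes \cite{fontaine} and no Bertini theorem for smoothness. Indeed
very few smooth projective schemes over $\Z$ are known. Those we have
found in the literature have cohomology of Tate type, and the richer
examples are stacks (see the survey \cite{payne}). One could therefore
hope that good reduction at all primes excludes these pathologies.

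The goal of this paper is to show that it does not, at any prime. The
examples are models of the Kuga--Sato varieties of level one. The cause
of the failure is the observation on which \cite{ss} rests: a sum of
commuting elements of square zero has divided powers.

\subsection{Summary of main definitions and results.}

For $n\geq5$ we define a scheme $X_n$ in Definition \ref{defX}. By
Theorem \ref{model} it is smooth and projective over $\Z$, of relative
dimension $n$, and contains $M_{1,n}$ as an open subscheme that is dense
in each fiber. The main results are Theorems \ref{main},
\ref{divisible} and \ref{torsion}. They hold for all primes $p$,
including $p=2$, and say the following.

\begin{enumerate}
\item If $n\geq 2p+11$, then $X_n\otimes\fp$ has a nonzero closed global
form whose de Rham class is zero. Hence its Hodge to de Rham spectral
sequence does not degenerate at $E_1$.
\item If $m\geq2$ and $n\geq 2m^2+8m+11$, then $X_n$ has a closed global
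form, nonzero modulo every prime, whose class in $H_{dR}(X_n/\Z)$ is
divisible by $m$.
\item If $n\geq 14p+3$, then the crystalline cohomology of
$X_n\otimes\fp$ has nonzero torsion in degree $14p-1$.
\end{enumerate}

The consequences for Hodge numbers and Frobenius are in Corollary
\ref{frob}. We do not claim that these bounds on $n$ are optimal.

\subsection{Elliptic curves.}\label{elliptic}

We fix notation and recall what we need from \cite{dr} and
\cite[Appendix 1]{katz}. Let $V=\Spec\Z[a_1,a_2,a_3,a_4,a_6]$ be the
base of the projective Weierstrass curve $E$,
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,$$
with origin $p_1$. The symbols $b_i,c_4,c_6,\Delta$ have their usual
meaning. The group of coordinate changes is $G=U\rtimes\gm$. Here $U$
consists of the substitutions $(x,y)\mapsto(x+r,y+sx+t)$, and $\gm$
gives $a_i,x,y$ the weights $i,2,3$. A point of a scheme over $V$ is
\emph{cuspidal} if $c_4=\Delta=0$ there. Over an algebraically closed
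field the cuspidal points of $V$ form the $U$-orbit of the origin, which
has codimension two. The quotient of their complement by $G$ is the
stack $\cM=\overline{M}_{1,1}$. We write $\infty$ for its divisor
$\Delta=0$.

Let $\lambda$ and $\cH$ be the direct images of $\omega_E$ and
$\omega_E(2p_1)$. They are $G$-equivariant vector bundles on all of $V$,
and $\cH/\lambda=\lambda^{-1}$, so $\cH$ has a perfect alternating
pairing $\langle\,,\rangle$. Where $\Delta\neq0$ we have
$\cH=H^1_{dR}(E)$. On $\cM$ the Gauss--Manin connection
$\nabla:\cH\to\cH\otimes\Omega^1(\infty)$ respects the pairing and
induces the Kodaira--Spencer isomorphism
$\lambda^2\simeq\Omega^1(\infty)$. Thus a cusp form of weight $w$ is a
section of $\lambda^w(-\infty)=\lambda^{w-2}\otimes\Omega^1$. Over $\Z$
or $\fp$ it is determined by its $q$-expansion. On the Tate curve over
$\Z[[q]]$ there is a basis $\omega,\eta$ of $\cH$, with $\omega$ the
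canonical differential, such that
\begin{equation}\label{tate}
\nabla\omega=\eta\,\frac{dq}{q},\qquad\nabla\eta=0 .
\end{equation}
We put $\theta=q\,d/dq$.

\subsection{Main constructions.}

A cusp form $F$ of weight $k+2$ gives a form
$F\,dz_1\cdots dz_k\,dq/q$ on the $k$-th fiber power of the universal
elliptic curve. On $\cH^{\otimes k}$ the Kodaira--Spencer operator is a
sum of $k$ commuting operators of square zero, so its $j$-th power is
divisible by $j!$. Integrating by parts $j$ times then produces cusp
forms whose classes are divisible by $j!$. Modulo $p$ the simplest case
is the form of weight $2p+12$ with $q$-expansion $\theta\Delta$, which
turns out to be exact. The integration by parts is the classical
reduction of de Rham classes to modular forms (see \cite{scholl,ks}, and
\cite{katztheta} for $\theta$ modulo $p$); we keep track of its
denominators. Fiber powers with nonzero Kodaira--Spencer map also appear
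in \cite{petrov}, where they give non-semisimple Sen operators.

To turn this computation into a statement about a scheme over $\Z$ we
must remove the automorphisms of $\overline{M}_{1,n}$, which are wild at
$2$ and $3$. We do so by allowing curves with a few singularities worse
than nodes. The scheme $X_n$ is modeled on Smyth's space
$\overline{M}_{1,n}(4)$, defined over $\Z[1/6]$ in \cite{smyth}, and on
his polarization. Lekili and Polishchuk \cite{lp} constructed
$\overline{M}_{1,n}(n-1)$ over $\Z$, and the charts of Lemma
\ref{charts} are essentially theirs. We obtain $X_n$ as an invariant
theory quotient of an iterated universal curve (Sec. \ref{sectower} and
\ref{secX}). The new curves occur in codimension two, and this lets us
extend the necessary cocycles across them (Sec. \ref{transfer}).

\section{The tower of universal curves.}\label{sectower}

By a \emph{curve} over a noetherian scheme $S$ we mean a flat projective
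$S$-scheme whose fibers are Gorenstein of pure dimension one.
\emph{Markings} are disjoint sections in the smooth locus. The following
is Knudsen's construction \cite{knudsen}. He treats nodal curves, so we
give the proof in the Appendix.

\begin{lemma}\label{knudsen}
Let $C$ be a curve over $S$ and $\sigma$ any section, with ideal $I$.
Let $c:C'=\operatorname{Proj}\operatorname{Sym}I^\vee\to C$.
\begin{enumerate}
\item $C'$ is a curve over $S$, with $Rc_*\cO=\cO$ and
$\omega_{C'}=c^*\omega_C$. Its formation commutes with base change and
is \'etale local on $C$.
\item The map $c$ is an isomorphism except over the points of $\sigma$
at which $C/S$ is not smooth. Over those its fiber is $\mathbb P^1$.
\item The element $1\in I^\vee$ cuts out a section $\sigma'$ of $C'$. It
lifts $\sigma$ and lies in the smooth locus.
\item Suppose that $C$ is locally a plane curve $u\alpha=v\beta$, where
$u,v$ are coordinates and $I=(u,v)$. Then over this chart $C'-\sigma'$
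is given by $vw=\alpha$, $uw=\beta$, with a new coordinate $w$.
\end{enumerate}
\end{lemma}

\begin{definition}
We define schemes $P_i$ and curves $C_i\to P_i$ with markings
$p_1,\dots,p_i$. Let $P_1=V$ and $C_1=E$. Put $P_{i+1}=C_i$. Apply Lemma
\ref{knudsen} to the diagonal section of $C_i\times_{P_i}P_{i+1}$, and
then blow up the loci $(p_j,p_j)$, $j\leq i$, where the diagonal meets
the old markings. The result is $C_{i+1}$. Its markings are the strict
transforms of the old ones and of $\sigma'$. Write $c:C_{i+1}\to C_i$
for the projection to the first factor.
\end{definition}

The blow-up takes place where the product is smooth over $P_i$, and it
attaches a rational tail in the usual way. The group $G$ acts on
everything. Each $P_i$ is flat and projective over $V$. Hence $P_i$ and
its geometric fibers over $\Z$ are integral, and in each such fiber the
cuspidal locus has codimension two. The \emph{interior} of $P_n$
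consists of smooth Weierstrass curves with $n$ distinct points. Its
quotient by $G$ is $M_{1,n}$.

Define divisors $D_i$ and closed subsets $\Sigma_i$ of $C_i$ by
$$D_1=p_1,\qquad D_{i+1}=c^*D_i+p_{i+1},$$
$$\Sigma_1=\operatorname{Sing}(C_1/P_1),\qquad
\Sigma_{i+1}=c^{-1}(\Sigma_i)\cap\operatorname{Sing}(C_{i+1}/P_{i+1}).$$
By induction $\Sigma_i$ is the set of singular points of the fibers that
lie outside $D_i$. In a fiber, $D_i$ consists of the markings and of
trees of rational curves attached by nodes.

\begin{definition}
Let $z$ be a geometric point of $P_n$, with images $z_i\in P_i=C_{i-1}$.
An index $i\geq2$ is \emph{leading} if $z_i\notin D_{i-1}$, and
\emph{singular} if $z_i\in\Sigma_{i-1}$. The index $1$ is always
leading. Let $\ell(z)$ be the number of leading indices, and let
$P_n^\circ$ be the open set where $\ell=n$.
\end{definition}

Singular indices are leading. Being leading is an open condition on $z$
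and being singular is a closed one.

Put $\Psi_1=\lambda$, and let $\Psi_{i+1}=\omega_{C_i}(p_1+\dots+p_i)$,
a line bundle on $P_{i+1}$. We pull all of them back to $P_n$ and use
additive notation.

\begin{lemma}\label{ample}
The bundle $N=2(\Psi_1+\dots+\Psi_n)-9\lambda$ is ample on $P_n$. If $z$
is fixed by $\gm$, then $\gm$ acts on the fiber $N_z$ as it does on
$(2\ell(z)-9)\lambda$.
\end{lemma}

\begin{proof}
Lemma \ref{knudsen} and the formula for the canonical class of a blow-up
give, on $C_{i+1}$,
\begin{equation}\label{psi}
\Psi_{i+2}=c^*\Psi_{i+1}+p_{i+1}.
\end{equation}
Since $\Psi_2=\lambda+p_1$, we get $\Psi_{i+1}=\lambda+D_i$. The residue
trivializes $\Psi_{i+1}$ equivariantly along each marking.

By (\ref{psi}) and induction, $\Psi_{i+2}$ has non-negative degree on
every complete curve in a fiber over $V$: this is clear if the curve is
not contained in $p_{i+1}$, and otherwise the degree is zero. It is also
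ample on the fibers of $C_{i+1}\to P_{i+1}$, because a component
contracted by $c$ contains $p_{i+1}$. So some positive combination of
the $\Psi_i$ is ample over $V$ and all of them are nef over $V$. Hence
every positive combination is ample. As $V$ is affine and $\lambda$
comes from $V$, the bundle $N$ is ample.

If $i$ is leading, the fiber of $\Psi_i$ at $z$ is that of $\lambda$.
Otherwise apply $c$ repeatedly to $z_i$ until it lands on a marking. By
(\ref{psi}) the fiber of $\Psi_i$ is then equivariantly trivial.
\end{proof}

\begin{lemma}\label{charts}
The schemes $P_m^\circ$ are smooth over $\Z$ for $m\leq5$. Moreover
$P_5^\circ=U\times\A^6$, where $U$ acts by translation on the first
factor and $\gm$ acts on $\A^6$ with all weights equal to $1$. The points
of $U\times\{0\}$ are cuspidal and have four singular indices.
\end{lemma}

\begin{proof}
The scheme $P_{m+1}^\circ$ is the complement of the markings in the
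curve over $P_m^\circ$. We compute these affine curves by Lemma
\ref{knudsen}(4).

Use $r$ and $t$ to move $z_2$ to $(0,0)$. The equation becomes
$$y(y+a_1x+a_3)=x(x^2+a_2x+a_4).$$
The next curve has a new coordinate $u$ with $xu=y+a_1x+a_3$.
Eliminating $y$, it is
$$u(xu-a_1x-a_3)=x^2+a_2x+a_4.$$
The remaining parameter $s$ of $U$ translates $u$, so we can normalize
$z_3$ to be $(x,u)=(x_0,0)$. The right side is then
$(x-x_0)(x+x_0+a_2)$. The next curve has a new coordinate $v$ with
$uv=x+x_0+a_2$. Eliminating $x$, it is
\begin{equation}\label{cubic}
uv(u-v)-a_1uv+bu+b'v+d=0,
\end{equation}
where $b=-x_0-a_2$, $b'=2x_0+a_2$ and $d=a_1(x_0+a_2)-a_3$. Thus
$P_3^\circ=U\times\Spec\Z[a_1,b,b',d]$, and $u,v$ have weight $1$.

Choosing $z_4=(u_0,v_0)$ on (\ref{cubic}) eliminates $d$. The equation
then reads $(u-u_0)\alpha=(v-v_0)\beta$, where $\alpha-b$ and $\beta+b'$
are quadratic forms in $a_1,u_0,v_0,u,v$. The equations
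$(v-v_0)w=\alpha$ and $(u-u_0)w=\beta$ of $P_5^\circ$ eliminate $b$ and
$b'$. What is left is the affine space with coordinates
$a_1,u_0,v_0,u,v,w$, all of weight $1$.

At its origin the four curves are $y^2=x^3$, $xu^2=x^2$, $uv(u-v)=0$ and
an intersection of two quadric cones in $\A^3$. Each time the chosen
point is the singular one.
\end{proof}

\begin{lemma}\label{smooth}
Let $z$ be a geometric point of $P_n$ which is either not cuspidal or has
at most three singular indices. Then $P_n$ is smooth over $\Z$ at $z$. If
in addition $\ell(z)\geq5$, the stabilizer of $z$ in $G$ is the trivial
group scheme.
\end{lemma}

\begin{proof}
Consider the nodes of the fiber of $C_i$ over $z_i$; if $z$ is cuspidal,
consider only those on $D_i$. Near the $j$-th of them $C_i$ is \'etale
locally $uv=t_j$, with $t_j$ a function on an \'etale neighborhood of
$z_i$. If $z$ is not cuspidal, put $Z_i=\Spec\Z$. Otherwise put
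$Z_i=P_m^\circ$, where $m-1$ is the number of singular indices up to $i$.

We claim that an \'etale neighborhood of $z_i$ has a map to $Z_i$ which
together with $t_1,\dots,t_h$ gives a smooth map to $Z_i\times\A^h$, and
that in the cuspidal case $C_i$ is the pullback of $C_m$ near the points
of $\Sigma_i$ over $z_i$. For $i=1$ this is trivial, except for a nodal
cubic, where it follows from the smoothness of $C_1$ over $\Z$. There
are three cases in the passage from $i$ to $i+1$.

If $z_{i+1}$ is a smooth point of its fiber, then $P_{i+1}\to P_i$ is
smooth there and the curve is unchanged near its singular points. A new
node appears if $z_{i+1}$ is a marking. Its parameter is a local equation
of that marking, which is a coordinate along the fiber.

If $z_{i+1}$ is one of our nodes, then $P_{i+1}$ is obtained by adjoining
$u_0,v_0$ with $u_0v_0=t_j$. By Lemma \ref{knudsen}(4) the new curve is
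$uw=u_0(w-1)$, $v(w-1)=v_0w$. It has two nodes, with parameters $u_0$ and
$v_0$, and these replace $t_j$.

If $z$ is cuspidal and $z_{i+1}\in\Sigma_i$, then locally
$P_{i+1}=P_i\times_{P_m^\circ}P_{m+1}^\circ$, and the claim follows from
compatibility with base change. This proves the claim, and smoothness
follows from Lemma \ref{charts}.

At an index that is not leading, $c$ identifies the complement of
$D_{i+1}$ in the fiber with the complement of $D_i$. At a leading index
the first complement is obtained from the second by Lemma \ref{knudsen}.
So the first five leading indices determine a point $z'\in P_5^\circ$.
These identifications are functorial, so an element of $G(R)$, for any
algebra $R$ over the field of $z$, fixes $z'$ if it fixes $z$. By
hypothesis $z'\notin U\times\{0\}$, and Lemma \ref{charts} shows that its
stabilizer is trivial.
\end{proof}

\section{The scheme $X_n$.}\label{secX}

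\begin{definition}\label{defX}
For $n\geq5$ let
$$X_n=\operatorname{Proj}\bigoplus_{j\geq0}H^0(P_n,jN)^G.$$
Let $P_n^{ss}$ be the open set where some invariant section of positive
degree does not vanish.
\end{definition}

The group $G$ is not reductive, but the following Lemma reduces the
quotient to one by $\gm$.

\begin{lemma}\label{coarse}
The stack $[P_n/U]$ has a coarse space $Q$ which is projective over an
affine scheme of finite type over $\Z$. A multiple of $N$ descends to an
ample $\gm$-linearized bundle on $Q$.
\end{lemma}

\begin{proof}
The statement is local on $\Spec\Z$. Over $\Z[1/3]$ let $V'\subset V$ be
given by $a_2=a_4=a_6=0$, and over $\Z[1/2]$ by $a_1=a_3=a_6=0$. In both
cases the origin is the only cuspidal point in a geometric fiber of $V'$.
A field-valued point of $U$ that preserves $y^2=x^3$ fixes the cusp and
its tangent line, so it is trivial. Thus $U\times V'\to V$ is a map of
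positively graded affine spaces of the same dimension whose zero fiber is
supported at the origin. Such a map is finite, flat and surjective.

It follows that $P'=P_n\times_VV'$ is a finite flat cover of $[P_n/U]$.
Since $P'$ is quasi-projective, the quotient $Q$ by the resulting finite
flat groupoid is a scheme and $P'\to Q$ is finite and surjective
\cite[V, 4.1]{sga}. The scheme $Q$ is proper over the corresponding
quotient of $V'$, which is affine. Norms of local generators of $N$ are
invariant generators of a multiple of $N$, so this multiple descends. It
is ample because its pullback to $P'$ is. The group $\gm$ preserves $V'$
and normalizes $U$, so it acts on all of this.
\end{proof}

\begin{theorem}\label{model}
The scheme $X_n$ is smooth and projective over $\Z$ with geometrically
integral fibers of dimension $n$, and $P_n^{ss}\to X_n$ is a $G$-torsor.
The set $P_n^{ss}$ contains all points with $\Delta\neq0$ whose first
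five indices are leading. In particular $M_{1,n}\subset X_n$.
\end{theorem}

\begin{proof}
By Lemma \ref{coarse}, $X_n$ is the invariant theory quotient of $Q$ by
$\gm$, and $P_n^{ss}$ is the preimage of $Q^{ss}$. The weights on $V$ are
positive, so $X_n$ is projective over $\Z$.

Suppose that an orbit map $\tau\mapsto\tau^{\pm1}z$ extends to $\tau=0$.
Call the order of vanishing at $0$ of an invariant rational section of a
linearized bundle its \emph{weight}. By the Hilbert--Mumford criterion
$z$ is semistable if and only if $N$ has non-negative weight for each of
the two limits that exists in $Q$.

Consider first the direction $a_i\mapsto\tau^ia_i$, for which $\lambda$
has weight $1$. The limit $z_0$ exists in $P_n$, and by Lemma \ref{ample}
the weight of $N$ is $2\ell(z_0)-9$. So a semistable point has
$\ell(z)\geq\ell(z_0)\geq5$. If the first five indices are leading for
$z$, they are leading for $z_0$, because all weights on $U\times\A^6$ are
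positive. If also $\Delta(z)\neq0$, the opposite limit does not exist,
and $z$ is semistable.

Now let $z$ be semistable and cuspidal. Moving it by $U$, we may assume
that it lies over the origin of $V$. Then the opposite limit $z_\infty$
exists in $P_n$ and gives the weight $9-2\ell(z_\infty)$. So
$\ell(z_\infty)\leq4$. The index $1$ and the singular indices of $z$ are
leading for $z_\infty$, hence $z$ has at most three singular indices.

By Lemma \ref{smooth}, $P_n^{ss}$ is smooth over $\Z$ and all its
stabilizers are trivial. Therefore $P_n^{ss}\to Q^{ss}$ is a $U$-torsor
and $Q^{ss}\to X_n$ is a $\gm$-torsor. The Theorem follows.
\end{proof}

The curves $E$ and $C=C_n$, the markings, and the bundles $\lambda$ and
$\cH$ descend to $X_n$. Outside the cuspidal locus, which has codimension
at least two in every fiber, $C$ is a stable pointed curve and $X_n$ maps
to $\cM$.

\section{De Rham classes of cusp forms.}

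\subsection{Integration by parts.}\label{parts}

Fix $k\geq1$ and work on $\cM$. Choose a local basis $\omega,\eta$ of
$\cH$ with $\omega\in\lambda$. Let $e_i\in\cH^{\otimes k}$ be the sum of
all the tensors having $\eta$ in $i$ places and $\omega$ in the others.

\begin{definition}
Let $L_i\subset\cH^{\otimes k}$ be the span of $e_0,\dots,e_i$, and put
$\operatorname{gr}_i=L_i/L_{i-1}=\lambda^{k-2i}$. The \emph{leading term}
of a section of $L_i$ is its image in $\operatorname{gr}_i$.
\end{definition}

The bundle $L_i$ consists of the symmetric tensors in the $(k-i)$-th step
of the Hodge filtration, so it does not depend on the basis. The
connection maps $L_{i-1}(-\infty)$ to $L_i\otimes\Omega^1$. A tensor with
$i$ factors $\eta$ arises in $i$ ways from tensors with $i-1$ such
factors. So on leading terms $\nabla$ induces $i\kappa_i$, where
$$\kappa_i:\operatorname{gr}_{i-1}(-\infty)\to
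\operatorname{gr}_i\otimes\,\Omega^1$$
is the isomorphism given by Kodaira--Spencer.

In the basis (\ref{tate}) we have
$\nabla(ge_i)=(\theta g\,e_i+(i+1)g\,e_{i+1})\,dq/q$. Therefore the
operator
\begin{equation}\label{Pi}
\Pi\Big(\sum_i g_ie_i\,\frac{dq}{q}\Big)=\sum_i\frac{(-\theta)^ig_i}{i!}
\end{equation}
kills $\nabla L_{k-1}$. On $L_0\otimes\Omega^1$, whose sections are the
cusp forms of weight $k+2$, it is the $q$-expansion. Modulo $p$ it is
defined on $L_{p-1}\otimes\Omega^1$ and kills $\nabla L_{p-2}$.

\begin{lemma}\label{modp}
Let $f$ be a cusp form of weight $w\geq2$ over $\fp$ and let $k=w+2p-2$.
There is a section $s$ of $L_{p-1}(-\infty)$ on $\cM\otimes\fp$, with
leading term $f$, such that $F=\nabla s$ lies in $L_0\otimes\Omega^1$.
The $q$-expansion of $F$ is $\pm\theta f$.
\end{lemma}

\begin{proof}
Locally lift $f$ to a section $s$ of $L_{p-1}(-\infty)$. Since
$p\kappa_p=0$, we have $\nabla s\in L_{p-1}\otimes\Omega^1$. The map of
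\'etale sheaves
$$\nabla:L_{p-2}(-\infty)\to(L_{p-1}/L_0)\otimes\Omega^1$$
is bijective, its graded pieces being $i\kappa_i$ with $0<i<p$. So there
is exactly one lift with $\nabla s\in L_0\otimes\Omega^1$, and the local
lifts glue. Finally
$$F(q)=\Pi\nabla(fe_{p-1})=\frac{(-\theta)^{p-1}\theta f}{(p-1)!}
=\pm\theta f,$$
because $\theta^p=\theta$ on $\fp[[q]]$.
\end{proof}

\begin{lemma}\label{integral}
Let $m\geq2$ and $k=2m^2+8m+10$. On $\cM$ there are sections $t$ of
$L_m\otimes\Omega^1$ and $s$ of $L_{m-1}(-\infty)$ such that
$F=m!\,t-\nabla s$ lies in $L_0\otimes\Omega^1$, and the coefficient of
$q$ in $F$ is $\pm1$ modulo $m$.
\end{lemma}

\begin{proof}
Lifts are no longer unique, so we first provide a supply of them. Let
$\omega$ be the invariant differential of the Weierstrass equation. The
identity
$$12(c_4x+b_2b_4-18b_6)=c_4(12x+b_2)+c_6$$
shows that $\xi=(c_4x+b_2b_4-18b_6)\,\omega$ is $U$-invariant. It is thus
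a section of $\cH\otimes\lambda^5$ with image $\pm c_4$ in $\lambda^4$.
The sum of the tensors with $\xi$ in $i$ places and $\omega$ in the
others is a global section of $L_i\otimes\lambda^{6i-k}$ with leading
term $\pm c_4^i$. Consequently, after twisting by any line bundle, a
global section of $\operatorname{gr}_i$ divisible by $c_4^{a+i}$ lifts to
a global section of $L_i$ divisible by $c_4^a$.

The cusp form $f=\Delta c_4^{m(m+3)/2}$ has weight $k-2m+2$, so it is a
section of $\operatorname{gr}_m\otimes\,\Omega^1$. Lift it to a section
$t=t_m$ of $L_m\otimes\Omega^1$ divisible by $c_4^{m(m+1)/2}$. Suppose
that $i\geq1$ and $t_i$ is a section of $L_i\otimes\Omega^1$ divisible by
$c_4^{i(i+1)/2}$. Apply $\kappa_i^{-1}$ to its leading term, and lift the
result to a section $s_i$ of $L_{i-1}(-\infty)$ divisible by
$c_4^{i(i-1)/2+1}$. Then
$$t_{i-1}=i\,t_i-\nabla s_i$$
lies in $L_{i-1}\otimes\Omega^1$ and is divisible by $c_4^{i(i-1)/2}$. In
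the end $F=t_0$ has the form $m!\,t-\nabla s$. By (\ref{Pi}),
$$F(q)=m!\,\Pi(t)\equiv(-\theta)^mf\pmod m,$$
and $f=q+\cdots$.
\end{proof}

\subsection{From the modular curve to $X_n$.}\label{transfer}

Write $X=X_n$. Let $\cA^i$ be the sheaf of rational $i$-forms on $X$,
relative to $\Z$, that are regular where $\Delta\neq0$ and have at most
logarithmic poles at the generic points of $\Delta=0$. Then $\cA^\bullet$
is a differential graded algebra. Since $X$ is smooth, regularity can be
checked in codimension one. This gives three facts: a local equation of
$\Delta$ multiplies $\cA^\bullet$ into $\Omega^\bullet_X$; pullback of
logarithmic forms from $\cM$ extends to a map $\lambda^2\to\cA^1$; and
the Gauss--Manin connection extends to $\cH\to\cH\otimes\cA^1$.

Let $2\leq l\leq n$. Locally on $X$ there are sections $\zeta$ of
$\omega_C(p_1+p_l)$ with residue $1$ at $p_l$, and two of them differ by
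a section of $\lambda$. This follows from duality, since the fibers of
$C$ have $h^0(\cO)=h^1(\cO)=1$. Over $M_{1,n}$ such a $\zeta$ has a class
$[\zeta]$ in the logarithmic de Rham cohomology $\cH_l$ of
$E-\{p_1,p_l\}$, which is an extension of bundles with connection
$$0\to\cH\to\cH_l\to\cO\to0 .$$
The residue of $\zeta$ is constant, so $\gamma_\zeta=\nabla[\zeta]$ is a
closed $1$-form with values in $\cH$.

\begin{lemma}\label{log}
The form $\gamma_\zeta$ is a section of $\cH\otimes\cA^1$ on the whole
open set where $\zeta$ is defined.
\end{lemma}

\begin{proof}
It suffices to look at the generic points of the divisors in
$X-M_{1,n}$. They have characteristic zero and $C$ is a stable curve
there. In this situation the logarithmic de Rham cohomology of
$(C,p_1+p_l)$ is the canonical extension of $\cH_l$, so its connection
has logarithmic poles with nilpotent residue \cite[Sec. 5]{sz}. It
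contains $[\zeta]$, and it induces the given extension of $\cH$. This
settles the divisors on which $\Delta=0$.

Along any other divisor the vanishing cycle bounds a disc in $E$. Its
class therefore lies in the radical of the intersection form on
$H_1(E-\{p_1,p_l\})$. By the Picard--Lefschetz formula the monodromy is
trivial, so the residue is zero and there is no pole.
\end{proof}

Choose sections $\zeta_a$ on an open cover of $X$. We have
$\gamma_{\zeta_a}-\gamma_{\zeta_b}=\nabla(\zeta_a-\zeta_b)$. So the
differences $\zeta_a-\zeta_b$ and the forms $\gamma_{\zeta_a}$ make up a
\v{C}ech cocycle $\nu_l$ of total degree one for the complex
$\cH\otimes\cA^\bullet$.

\begin{definition}
For $k\leq n-1$ let $\nu=\nu_{n-k+1}\cup\dots\cup\nu_n$. It is a cocycle
of total degree $k$ for $\cH^{\otimes k}\otimes\cA^\bullet$.
\end{definition}

Let $\Lambda$ be $\Z$ or $\fp$. Let $s$ be a section of
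$\cH^{\otimes k}(-\infty)$ and $t$ a section of
$\cH^{\otimes k}\otimes\Omega^1=\cH^{\otimes k}\otimes\lambda^2(-\infty)$
on $\cM\otimes\Lambda$. Their pullbacks are $\Delta$ times sections of
vector bundles, defined outside codimension two, so they extend to
$X\otimes\Lambda$. Using the pairing on $\cH^{\otimes k}$ we obtain maps
$$\langle s,-\rangle,\ \langle t,-\rangle:\
\cH^{\otimes k}\otimes\cA^\bullet\to\Omega^\bullet_{X\otimes\Lambda}$$
of degrees $0$ and $1$. The form $t$ is closed because $\cM$ has relative
dimension one, so $\langle t,-\rangle$ is a map of complexes. If
$t=\nabla s$, then $\langle s,-\rangle$ is a homotopy from it to zero.
(Both identities can be checked on $M_{1,n}\otimes\Lambda$, as the target
is locally free.) Thus we have a linear map
\begin{equation}\label{class}
t\mapsto[t]=\langle t,\nu\rangle\in H^{k+1}_{dR}(X\otimes\Lambda/\Lambda),
\qquad[\nabla s]=0 .
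\end{equation}

\begin{lemma}\label{form}
Let $F$ be a cusp form of weight $k+2$ over $\Lambda$, viewed as a
section of $L_0\otimes\Omega^1$. Then $[F]$ is the class of a closed
global form $\varphi_F\in H^0(X\otimes\Lambda,\Omega^{k+1})$. If $F$ is
nonzero modulo $p$, so is $\varphi_F$.
\end{lemma}

\begin{proof}
Each term of $\nu$ of positive \v{C}ech degree has a tensor factor
$\zeta_a-\zeta_b$ in $\lambda$, and so pairs to zero with
$L_0=\lambda^{\otimes k}$. Hence the cocycle $\langle F,\nu\rangle$ is
concentrated in \v{C}ech degree zero, which means that it is a closed
global form.

On a fixed complex elliptic curve, the reciprocity law for differentials
of the first and third kind says that the determinant of the periods of
$\omega$ and $\zeta$ is $\pm2\pi i\int_{p_1}^{p_l}\omega$.
Differentiating, we find
$\langle\omega,\gamma_\zeta\rangle=\pm p_l^*\omega$ in
$\Omega^1_{M_{1,n}/\cM}$. This sheaf is flat over $\Z$, so the identity
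holds over $\Z$. Writing $F=\omega^{\otimes k}\otimes\alpha$ with
$\alpha\in\Omega^1_\cM$, we get on $M_{1,n}\otimes\Lambda$
$$\varphi_F=\pm\,\alpha\wedge p_{n-k+1}^*\omega\wedge\dots\wedge
p_n^*\omega .$$
The map $M_{1,n}\to\cM$ is smooth and the $p_l^*\omega$ with
$2\leq l\leq n$ are a basis of its relative differentials. The last
statement follows.
\end{proof}

\section{Degeneration, torsion and Frobenius.}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $p$ be any prime and $n\geq2p+11$. Then the reduction modulo $p$ of
the smooth projective $\Z$-scheme $X_n$ has a nonzero closed global form
of degree $2p+11$ whose class in de Rham cohomology is zero. In
particular the Hodge to de Rham spectral sequence of $X_n\otimes\fp$ does
not degenerate at $E_1$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{modp} to $f=\Delta$, so that $k=2p+10\leq n-1$. We get
$F=\nabla s$ with $q$-expansion $\pm q+\cdots$. By Lemma \ref{form} the
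form $\varphi_F$ is not zero, and by (\ref{class}) its class is zero. If
the spectral sequence degenerated at $E_1$, then $H^0(\Omega^{k+1})$
would inject into $H^{k+1}_{dR}$.
\end{proof}

\begin{remark}
The argument of Sec. \ref{transfer} applies equally, in the \'etale
topology, to the stack $\overline{M}_{1,n}$. So the conclusion of Theorem
\ref{main} also holds for $\overline{M}_{1,n}\otimes\fp$.
\end{remark}

\begin{cor}\label{frob}
Let $n\geq2p+11$ and $Y=X_n\otimes\fp$. The de Rham complex of $Y$ is not
the direct sum of its shifted cohomology sheaves, and some Hodge number
of $Y$ is larger than that of $X_n\otimes\mathbb Q$. If $n=2p+11$, the
rank of Frobenius on $H^n_{dR}(Y)$ is smaller than $\dim H^n(Y,\cO)$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, semicontinuity, and Hodge theory,
$$\sum h^{i,j}(Y)>\dim H_{dR}(Y)\geq\dim H_{dR}(X_n\otimes\mathbb Q)
=\sum h^{i,j}(X_n\otimes\mathbb Q).$$
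By the Cartier isomorphism a decomposition would make the first
inequality an equality. This gives the first two claims. Frobenius kills
forms of positive degree, so it factors through the map
$H^n_{dR}(Y)\to H^n(Y,\cO)$. For $n=2p+11$ the form $\varphi_F$ has top
degree and zero class. The image of this map is therefore orthogonal to
$\varphi_F$ under Serre duality, and so is a proper subspace.
\end{proof}

Under the hypotheses of Mazur's theorem \cite{mazur} the two numbers in
the last statement are equal. Thus those hypotheses cannot be dropped
even over $\Z$. The next result shows that the integral Hodge filtration
can be arbitrarily far from a filtration by direct summands.

\begin{theorem}\label{divisible}
Let $m\geq2$, $d=2m^2+8m+11$ and $n\geq d$. There is a closed form
$\varphi\in H^0(X_n,\Omega^d)$, nonzero modulo every prime, whose class
lies in $mH^d_{dR}(X_n/\Z)$.
\end{theorem}

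\begin{proof}
Take $F=m!\,t-\nabla s$ from Lemma \ref{integral}. By (\ref{class}) the
class of $\varphi_F$ is $m!\,[t]$. Write $\varphi_F=e\varphi$ with $e$ an
integer and $\varphi$ indivisible. By Lemma \ref{form}, $\varphi_F$ is
nonzero modulo each prime dividing $m$, so $e$ is prime to $m$. Hence the
class of $\varphi$ is divisible by $m$.
\end{proof}

Finally we use the case of Lemma \ref{modp} in which $F$ vanishes.

\begin{theorem}\label{torsion}
If $n\geq14p+3$, then $H^{14p-1}_{crys}(X_n\otimes\fp/\zp)$ has nonzero
torsion.
\end{theorem}

\begin{proof}
Apply Lemma \ref{modp} to $f=\Delta^p$, so that $k=14p-2\leq n-5$. Since
$\theta f=0$, the section $s$ is horizontal. Then $\langle s,-\rangle$ is
a map of complexes and we get a class
$\langle s,\nu\rangle\in H^k_{dR}(X\otimes\fp)$. We show that it does not
lift to $H^k_{dR}(X\otimes\zp)$. Its Bockstein image is then a nonzero
torsion element of $H^{k+1}_{dR}(X\otimes\zp)$, which is the crystalline
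cohomology group in question \cite{bo}.

Let $S$ be the interior of $P_{n-k}$ and $T$ its preimage in $P_n$. The
map $T\to S$ is projective, and it is smooth by the induction in the
proof of Lemma \ref{smooth}, with $S$ in the role of $Z_i$. The last $k$
markings give a map $\rho:T\to E^k$ over $S$, birational on each fiber.
As $n-k\geq5$, Theorem \ref{model} gives a map $T\to X$.

Let $\Lambda$ be $\zp$ or $\fp$. For $\beta\in H^k_{dR}(X\otimes\Lambda)$
define a section $R(\beta)$ of $\cH^{\otimes k}$ on $S\otimes\Lambda$ by
$$\langle R(\beta),a\rangle=\int_{T/S}\beta\cup\rho^*a,\qquad
a\in\cH^{\otimes k}\subset H^k_{dR}(E^k/S).$$
It is horizontal, and $R$ commutes with reduction modulo $p$.

We have $\int_{T/S}\nu\cup\rho^*a=\pm a$. Indeed, this is an identity
between maps of vector bundles on $S$ and can be checked on complex
fibers. There $\nu_l$ is the class of the extension $\cH_l$. When $p_l$
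runs through a loop in $E$, the monodromy changes a class of residue one
by the Poincar\'e dual of the loop, up to sign. So $\nu_l$ is, up to
sign, the pullback of the canonical element of $H^1(E)\otimes H^1(E)$
under the projection given by $p_l$, and the identity follows. In
particular $R(\langle s,\nu\rangle)=\pm s$.

If $\langle s,\nu\rangle$ lifted, then $s$ would be the reduction of a
horizontal section of $\cH^{\otimes k}$ on $S\otimes\zp$. In
characteristic zero the monodromy of $\cH$ is Zariski dense in $SL_2$, so
a horizontal section is an $SL_2$-invariant tensor. In a local basis
$\omega,\eta$ it involves only tensors with exactly $k/2=7p-1$ factors
$\eta$, and the same is then true of its reduction. But $s$ is a nonzero
section of $L_{p-1}$. This is a contradiction.
\end{proof}

\section{Appendix.}

\begin{proof}[Proof of Lemma \ref{knudsen}]
On a fiber, $I$ is the maximal ideal of a point of a Gorenstein curve. So
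there $\mathcal{E}xt^i(I,\cO)=0$ for $i>0$, the sheaf $I$ is reflexive,
and $I^\vee/\cO$ has length one. Since $I$ is flat over $S$, the same
vanishing holds on $C$, and $I^\vee$ is flat over $S$ and commutes with
base change \cite[Appendix]{knudsen}. The quotient $I^\vee/\cO$ is an
invertible sheaf on $\sigma$. Locally on $C$, lift a generator to
$\phi\in I^\vee$. We get an exact sequence
$$0\to I\to\cO^2\to I^\vee\to0,\qquad a\mapsto(-a\phi,a).$$
Thus $C'\subset C\times\mathbb P^1$ is given by $aw_1=(a\phi)w_0$ for
$a\in I$, and we have a sequence
\begin{equation}\label{res}
0\to I(-1)\to\cO_{C\times\mathbb P^1}\to\cO_{C'}\to0 .
\end{equation}
On a fiber, $\phi$ belongs to the total ring of fractions and
$w_1-\phi w_0$ is not a zero divisor, so the first map is injective on
fibers. Hence (\ref{res}) is exact, $C'$ is flat over $S$, and
$Rc_*\cO=\cO$.

Dualizing (\ref{res}) shows that $R\mathcal{H}om(\cO_{C'},\cO)$ is the
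cokernel of the injection $w_1-\phi w_0:\cO\to I^\vee(1)$, placed in
degree one. The quotient of $\cO^2(1)$ by $(w_1,-w_0)$ is $\cO(2)$, so
this cokernel is $\cO_{C'}(2)$. Therefore the relative dualizing complex
of $C'$ is, locally on $C$, isomorphic to $c^*\omega_C[1]$. So the fibers
of $C'$ are Gorenstein of pure dimension one, and
$c^*c_*\omega_{C'}\to\omega_{C'}$ is an isomorphism. By duality
$c_*\omega_{C'}=\omega_C$. This proves (1).

Where $C/S$ is smooth, and away from $\sigma$, the ideal $I$ is
invertible and $c$ is an isomorphism. At the other points $I^\vee$ needs
exactly two generators. This proves (2).

The element $1\in I^\vee$ is $w_0$, and its zero scheme on $C'$ is
$\sigma\times\{\infty\}$. The maximal ideal of this point on a fiber is
principal, so the fiber is smooth there. This proves (3).

In the situation of (4) the relations between $u$ and $v$ are generated
by $(v,-u)$ and $(\alpha,-\beta)$. So $v\mapsto\alpha$, $u\mapsto\beta$
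defines an element $\phi\in I^\vee$. It remains to see that $\phi$
generates $I^\vee/\cO$, for then the chart $w_0\neq0$ has the stated
equations. Put $h=u\alpha-v\beta$. If $\phi$ were regular at the origin
of a fiber, we could write $\alpha=v\psi+gh$ and $\beta=u\psi+g'h$ in the
local ring of the plane. This gives $h=(ug-vg')h$, so $h=0$, which is
absurd.
\end{proof}

\end{document}
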